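# Height pairings on threefolds and Silverman's specialization theorem in codimension two

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a homologically trivial one-cycle extends, on any regular model, to a cycle that is numerically trivial on the special fibre. Hence the Beilinson–Bloch height pairing exists unconditionally on every smooth projective threefold over a number field. Over function fields we obtain, for threefolds, a Picard-valued pairing of the kind conjectured by Rössler and Szamuely. We show that this pairing governs the arithmetic heights in a one-parameter family. We deduce Silverman's specialization theorem for codimension two cycles on arbitrary smooth projective varieties: a non-constant cycle becomes torsion only at algebraic points of bounded height.

## 1. Introduction

Cycles and Chow groups have rational coefficients. Let $\mathcal X$ be regular, flat and projective over a discrete valuation ring. A class of codimension $p$ on $\mathcal X$ is **flat** if it has degree zero on every $p$-dimensional subvariety of the special fibre.

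Beilinson [Be] and Bloch [Bl] defined a height pairing on homologically trivial cycles over a number field, assuming that such cycles have flat extensions. We use this numerical form of their hypothesis, as in [Zh2, §5]. Over the function field of a variety $B$, Rössler and Szamuely [RS] constructed a pairing with values in $H^2(B,\mathbf Q_\ell(1))$. They conjectured that it comes from a pairing with values in $\mathrm{Pic}(B)_{\mathbf Q}$, and that it has an arithmetic counterpart.

### Previous results

The height pairing is classical for divisors and zero-cycles, for algebraically trivial cycles, and in the case of good reduction. Flat extensions exist in general under the standard conjectures for the strata of a semistable fibre [BGS, Kü1, Zh1]. The main unconditional cases are triple products of curves [GrS], abelian varieties [Kü2], and products of a curve and a surface [Zh2]. Kahn [Ka] constructed a Picard-valued pairing on the subgroup of cycles that have flat extensions.

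For points on abelian varieties, Silverman [Si] and Tate [Ta] described the variation of the canonical height in a one-parameter family. Silverman deduced that specialization is injective outside a set of bounded height. Gao and Zhang [GZ] proved height inequalities for Ceresa and Gross–Schoen cycles; see [Gu] for generalized Ceresa cycles. They conjectured that in any family the heights are given by a line bundle on the base [GZ, Conj. 9.6]. For general cycles the archimedean asymptotics have been studied [BP, Na], and $\ell$-adic methods control specialization at points of bounded degree under a monodromy hypothesis [CT].

### New results

**Theorem A.**

1. *Let $\mathcal X$ be regular, flat and projective over an excellent discrete valuation ring, with smooth generic fibre $X$ of dimension at least $3$. Every homologically trivial one-cycle on $X$ has a flat extension to $\mathcal X$.*
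2. *For every smooth projective threefold $X$ over a number field, the Beilinson–Bloch pairing $CH^2(X)_{\rm hom}\times CH^2(X)_{\rm hom}\to\mathbf R$ is defined. Its local indices at finite places are rational numbers.*
3. *Let $B$ be a smooth variety over a perfect field $k$, and $X$ a smooth projective threefold over $k(B)$. The same construction gives a canonical pairing $CH^2(X)_{\rm hom}\times CH^2(X)_{\rm hom}\to \mathrm{Pic}(B)_{\mathbf Q}$. If $k$ is algebraically closed of characteristic $0$, it lifts the Rössler–Szamuely pairing, so [RS, Conj. 1.3] holds in this case.*

Homological triviality refers to any one prime $\ell$ invertible on the base.

Now let $B$ be a smooth projective curve over a number field $K\subset\mathbf C$. Let $X$ be a smooth projective variety over $K(B)$, extended to a smooth projective family $X_U$ over an affine open $U\subset B$. Both $B$ and $X$ are assumed geometrically connected. A class $z\in CH^2(X)$ has specializations $z_s\in CH^2(X_s)$ for $s\in U(\bar K)$. It also has a class $\mathrm{cl}(z)\in H^4(X_U(\mathbf C),\mathbf Q)$. All heights are normalized to be invariant under field extension.

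**Theorem B.** *Let $\dim X=3$ and $z,z'\in CH^2(X)_{\rm hom}$. Let $h_{\langle z,z'\rangle}$ be a Weil height for $\langle z,z'\rangle\in\mathrm{Pic}(B)_{\mathbf Q}$. Then*
$$\langle z_s,z'_s\rangle=h_{\langle z,z'\rangle}(s)+O(1)$$
*on points $s$ of bounded degree. More generally, it suffices that the residue degrees of $K(s)$ be bounded above a certain finite set of places of $K$.*

**Theorem C.** *Let $X$ have any dimension, and let $\Gamma\subset CH^2(X)$ be a finite-dimensional subspace on which $\mathrm{cl}$ is injective. Then*
$$\{s\in U(\bar K):\ \Gamma\to CH^2(X_s)\text{ is not injective}\}$$
*is a set of bounded height.*

Theorem C has no restriction on the degree of $s$ or on the reduction of the family. For a homologically trivial cycle, $\mathrm{cl}(z)\neq0$ says that its normal function is not constant up to torsion. The analogous statement for $CH^1$ is Silverman's theorem.

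**Corollary D.** *Let $\dim X=3$ and let $L$ be ample. Suppose that $z\in CH^2(X)_{\rm hom}$ has $\mathrm{cl}(z)\ne0$ and that $L\cdot z$ has torsion Albanese image. For all $D$ and $H$, only finitely many $s$ of degree at most $D$ satisfy $\langle z_s,z_s\rangle\le H$.*

In particular, the sign predicted by Beilinson's Hodge index conjecture holds at all but finitely many points of each degree.

**Scope.** In residue characteristic $p$, our extensions are numerically trivial on the special fibre. We do not prove that they are cohomologically trivial, so we make no comparison with $\ell$-adic pairings there. A recent preprint [Su] announces the Tate conjecture over finite fields. We have not verified it and do not use it. That conjecture would give another route to Theorem A(2). To our knowledge, Theorems B and C were not known even under the standard conjectures.

**Method.** For Theorem A we run the Hodge–Lefschetz argument of [BGS, Kü1] with divisors only, where the Hodge index theorem is available. The main difficulty in Theorems B and C is to bound the correction term at a bad prime over arbitrarily ramified extensions. We treat it as an energy and adapt the principles of Thomson and Rayleigh from electrical networks. Networks were used for heights on families of curves in [BHJ].

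**Conventions.** We use intersection theory with supports on regular schemes [GS1]. Such classes are combinations of localized Chern characters, so they act on the cycles of any scheme mapping to the given one [Fu, §§17, 18, 20]. We use the projection formula and the following base change rule without comment.

Let $\pi:\mathcal X\to\mathcal S$ be a flat projective family of threefolds, with $\mathcal X$ and $\mathcal S$ regular. Let $\xi$ be a class of codimension $4$ supported over a proper closed subset of $\mathcal S$. If a trait $s$ does not map into that subset, the degree of $\xi$ on $\mathcal X_s$, or on a modification of it, is $\mathrm{ord}(s^*\pi_*\xi)$.

## 2. Vertical cycles of codimension two

Let $R$ be a complete discrete valuation ring with residue field $k$. Let $\mathcal X/R$ be projective and strictly semistable of relative dimension $n\ge3$, with special fibre $Y=\sum Y_i$ and ample class $L$.

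The dual complex has a cell $\sigma$ for each connected component $Y_\sigma$ of an intersection of the $Y_i$. Put $\rho_\sigma=\deg_L Y_\sigma>0$. We give rational cochains the inner product $\sum\rho_\sigma f_\sigma g_\sigma$, and write $d$ for the coboundary and $d^*$ for its adjoint.

A **system** is a family $a=(a_i)$ with $a_i\in\mathrm{Pic}(Y_i)_{\mathbf Q}$. Its push-forward $[a]$ is a vertical class of codimension two, and every such class arises in this way. For an edge $\sigma:i\to j$ put
$$(\delta a)_\sigma=a_j|_{Y_\sigma}-a_i|_{Y_\sigma}.$$
Write $\gamma_\sigma$ for push-forward from $Y_\sigma$. Since $\sum Y_i$ is principal,
$$[a]|_{Y_i}=\sum_{\sigma\text{ from }i}\gamma_\sigma(\delta a)_\sigma. \tag{1}$$
Therefore
$$q(a,a'):=[a]\cdot[a']\cdot L^{n-3}=-\sum_{\text{edges }\sigma}(\delta a)_\sigma\cdot(\delta a')_\sigma\cdot L^{n-3}. \tag{2}$$

Call $a$ **primitive** if $(\delta a)_\sigma\cdot L^{n-2}=0$ for every edge. For a $0$-cochain $g$, write $gL$ for the system $(g_iL)$. By (2) and the Hodge index theorem, a primitive system $a$ satisfies
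$$q(a,a)\ge0,\qquad q(a,gL)=0,\qquad q(gL,gL)=-\|dg\|^2. \tag{3}$$
Moreover, $q(a,a)=0$ only if every $(\delta a)_\sigma$ is numerically trivial.

**Lemma 2.1.** *Every vertical class of codimension two has the form $[a]+[gL]$ with $a$ primitive.*

*Proof.* Attach to a system $a$ the $1$-cochain $\beta(a)_\sigma=(\delta a)_\sigma L^{n-2}/\rho_\sigma$. Then $\beta(gL)=dg$.

For a $1$-cochain $f$, define a system by $D(f)_i=\sum_{\sigma\text{ from }i}f_\sigma Y_\sigma$. Each $Y_\sigma$ occurs twice with opposite signs, so $[D(f)]=0$. Using again that $\sum Y_i$ is principal, we find
$$(\delta D(f))_\sigma=\sum_{\tau\supset\sigma}(df)_\tau\,Y_\tau ,$$
where $\tau$ runs over the triangles containing $\sigma$, oriented compatibly. Thus $\beta(D(f))=d^*df$.

It suffices to show that $\beta(a)$ is orthogonal to every harmonic $1$-cochain $f$. For then $\beta(a)=dg+d^*df'$, and $a-gL-D(f')$ is primitive. Regrouping by vertices gives
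$$(\beta(a),f)=-\sum_i a_i\cdot D(f)_i\cdot L^{n-2}. \tag{4}$$
Take $a=D(f)$ in (4). Since $df=0$, we get $\sum_i D(f)_i^2L^{n-2}=0$. Since $d^*f=0$, we have $D(f)_iL^{n-1}=0$ for each $i$. By the Hodge index theorem, every $D(f)_i$ is numerically trivial. So (4) vanishes for every $a$. ∎

**Proof of Theorem A(1).** First let $\mathcal X$ be as above, and let $\bar z$ be the closure of a homologically trivial one-cycle $z$. Systems modulo numerical equivalence form a finite-dimensional space. We show that the functional $a\mapsto\bar z\cdot[a]$ vanishes on the kernel of $q$. It then equals $-q(a_0,\cdot)$ for some $a_0$, and $\bar z+L^{n-3}[a_0]$ is flat.

Let $a$ lie in the kernel. By Lemma 2.1 we may assume $a=a'+gL$ with $a'$ primitive. Pairing with $a'$ and with $gL$, (3) shows that $dg=0$ and that each $(\delta a')_\sigma$ is numerically trivial. Hence each $(\delta a)_\sigma$ is a numerically trivial divisor class, and so it is homologically trivial.

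The Mayer–Vietoris spectral sequence of $Y_{\bar k}=\bigcup Y_{i,\bar k}$ degenerates at $E_2$, by weights. So the classes of the $a_i$ are the restrictions of a single class
$$\alpha\in H^2(Y_{\bar k},\mathbf Q_\ell(1))=H^2(\mathcal X_{R^{sh}},\mathbf Q_\ell(1)).$$
The number $\bar z\cdot[a]=\sum_i a_i\cdot(\bar z\cdot Y_i)$ is the degree of $\alpha$ on the special fibre of $\bar z$. It equals the degree of $\alpha$ on the geometric generic fibre $z$, which is zero.

In general we may complete the base ring and assume $\mathcal X$ connected. By [dJ, Thm. 6.5] there is an alteration $\varphi:\mathcal X'\to\mathcal X$, with $\mathcal X'$ projective and strictly semistable over a finite extension. Take a flat extension of $\varphi^*z$, push it forward, and divide by $\deg\varphi$. The result is flat by the projection formula, and it differs from $\bar z$ by a vertical class. ∎

The last paragraph also applies when the generic fibre of $\mathcal X$ is only regular, provided $z$ is pulled back from a homologically trivial cycle on a smooth projective variety.

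## 3. The height pairing

From now on the relative dimension is $3$. Let $\zeta,\zeta'\in CH^2(\mathcal X)$ be classes on a regular model over $R$ that are homologically trivial on the generic fibre. Choose vertical classes $b,b'$ such that $\zeta+b$ and $\zeta'+b'$ are flat. Define the **correction term**
$$c(\zeta,\zeta')=b\cdot\zeta'=-b\cdot b'=\zeta\cdot b',\qquad c(\zeta)=c(\zeta,\zeta).$$
These equalities show that it is symmetric and independent of the choices. For any vertical class $v$,
$$c(\zeta+v)=c(\zeta)-2\,\zeta\cdot v-v^2. \tag{5}$$
On a strictly semistable model, write $b=[a]+[gL]$ with $a$ primitive. By (3),
$$c(\zeta)=\|dg\|^2-A,\qquad\text{where } A:=[a]^2=-\zeta\cdot[a]\ge0. \tag{6}$$

If $\zeta,\zeta'$ extend cycles $z,z'$ with disjoint supports, their local index is
$$\langle z,z'\rangle_R=(\zeta+b)\cdot\zeta'=\zeta\cdot\zeta'+c(\zeta,\zeta')\in\mathbf Q. \tag{7}$$
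It is independent of the extensions. Flat classes pull back to flat classes. Hence $c$ and the local index are multiplied by the degree under an alteration, and by the ramification index under an extension of $R$.

For an arbitrary smooth projective threefold, we define the local index by pulling back to an alteration that has a regular model and dividing by the degree, as in [Zh2]. Any two alterations are dominated by a third, so the result is well defined.

**Lemma 3.1.** *In residue characteristic $0$, a flat class $\zeta$ vanishes in $H^4(Y_{\bar k},\mathbf Q_\ell(2))$.*

*Proof.* We may work over $\mathbf C$. Let $\tilde Y$ be the disjoint union of resolutions of the components of $Y$. On $\tilde Y$, the class $\zeta$ is a numerically trivial one-cycle. It is therefore homologically trivial, by hard Lefschetz and the $(1,1)$ theorem. So the class of $\zeta$ lies in $W_3H^4(Y)$. It is also a combination of Chern classes, and so defines a morphism of mixed Hodge structures $\mathbf Q(-2)\to H^4(Y)$. By strictness it is zero. ∎

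**Proof of Theorem A(2) and (3).** Over a number field, [dJ, Thm. 8.2] gives an alteration of $X$ with a regular projective integral model. By part (1), the hypothesis of Beilinson and Bloch holds on this model; only finitely many fibres need a correction. Pull back, apply their pairing, and divide by the degree.

For cycles with disjoint supports the result is
$$\frac1{[K:\mathbf Q]}\Big(\sum_{v\nmid\infty}\langle z,z'\rangle_v\log Nv+\sum_{K\hookrightarrow\mathbf C}\tfrac12\int_{z'}g_z\Big),\qquad dd^cg_z+\delta_z=0.$$
So it does not depend on the alteration.

Over $k(B)$, take an alteration $\pi:\mathcal X\to B$ of a projective model, with $\mathcal X$ smooth over $k$. Choose extensions $\zeta,\zeta'$ of the pulled-back cycles that are flat at all codimension one points of $B$. Define $\langle z,z'\rangle$ to be $\pi_*(\zeta\cdot\zeta')$ divided by the degree. For disjoint cycles this is the divisor whose multiplicities are the local indices, so it is canonical.

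In characteristic $0$, take for $\mathcal X$ a smooth model of $X$ itself. By Lemma 3.1, $\zeta$ and $\zeta'$ vanish in $H^0(B,R^4\pi_*\mathbf Q_\ell(2))$ once we remove a closed subset of codimension at least two from $B$. This removal does not change $H^2(B)$. For such extensions, the class of $\pi_*(\zeta\cdot\zeta')$ is the Rössler–Szamuely pairing [Ka, §2.5]. ∎

## 4. Semistable families

Let $T_1,\dots,T_r$ be effective Cartier divisors on a scheme $\mathcal S$. A projective family $\pi:\mathcal X\to\mathcal S$ is **semistable of type $(T_i)$** if there are effective Cartier divisors $D_{i\alpha}$ with $\sum_\alpha D_{i\alpha}=\pi^*T_i$ and with the following property. Near each point, suitable equations $x_{i\alpha}$ of the $D_{i\alpha}$ through that point define a smooth morphism to
$$\mathrm{Spec}\ \mathcal O_{\mathcal S}[x_{i\alpha}]\Big/\Big(\prod\nolimits_\alpha x_{i\alpha}-t_i\Big)_i ,$$
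where $t_i$ is an equation of $T_i$. This property is stable under any base change for which the $T_i$ remain divisors.

The next lemma is a form of a standard construction; compare [Ha].

**Lemma 4.1.** *If each $T_i$ is a nonnegative integral combination of effective Cartier divisors $T'_j$, there is a projective toroidal modification $\mathcal X'\to\mathcal X$ that is semistable of type $(T'_j)$.*

*Proof.* Order the divisors and put $P_{i\alpha}=\sum_{\alpha'\le\alpha}D_{i\alpha'}$. Two operations suffice.

To split $T_i=T'+T''$, blow up all the ideals $\mathcal O(-T')+\mathcal O(-P_{i\alpha})$. Above the equation $x_1\cdots x_m=t't''$ there is one chart for each $\alpha$. In it
$$x_\alpha=x'x'',\qquad t'=x_1\cdots x_{\alpha-1}x',\qquad t''=x''x_{\alpha+1}\cdots x_m .$$

To merge two equal divisors $T_1=T_2$, blow up all the ideals $\mathcal O(-P_{1\alpha})+\mathcal O(-P_{2\beta})$. The charts correspond to the ways of interleaving the two sequences of partial products. In each chart the successive quotients are coordinates, and their product is $t_1$. ∎

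We call $\mathcal X'$ a **refinement** of $\mathcal X$. We use two standard properties of these toroidal modifications.

- Over a locus where each $t'_j$ is zero or invertible, every open stratum of $\mathcal X'$ is a torsor under a split torus over an open stratum of $\mathcal X$.
- Over the generic point of a double locus of a fibre, the modification replaces a node by a chain of projective lines.

**Lemma 4.2.** *Let $V\to B$ be a projective family of threefolds over a projective curve over a $p$-adic field $F$. After a finite extension of $F$, with ring of integers $R$, there exist:*

- *a regular strictly semistable projective curve $\mathcal S/R$ with disjoint sections, called punctures;*
- *a family $\mathcal X\to\mathcal S$ with geometrically connected fibres, semistable of the type given by the punctures and the components of the special fibre;*
- *compatible alterations $\mathcal S_F\to B$ and $\mathcal X_F\to V$.*

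*We may moreover assume that $\mathcal X\to\mathcal S$ is obtained from another such family $\mathcal X_0\to\mathcal S_0$ by blowing up the closed point of each puncture and refining the pull-back.*

*Proof.* Start with any projective integral model. By [Te, Thm. 4.3.1], projective alterations of source and base make it a log smooth morphism between regular schemes with strict normal crossings boundaries. The boundary upstairs is the inverse image of the boundary downstairs.

By [ALT, Thm. 2.7 and §4], a map of cone complexes becomes semistable after a projective subdivision and a lattice alteration of the base, followed by a projective subdivision of the source. This result is combinatorial and holds in every characteristic. So, after blowing up the base and extracting roots of local equations of its boundary, the family has a semistable toroidal modification.

By semistable reduction for curves, the new base is dominated by a curve $\mathcal S_0$ as in the statement. We choose it so that the geometric components of the generic fibre are defined over it, and keep one component. Apply Lemma 4.1. Then blow up the closed points of the punctures and apply Lemma 4.1 again. ∎

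### Energy

Let $R$ have algebraically closed residue field. Let $\mathcal W/R$ be a family of threefolds, semistable of some type, with connected special fibre and ample class $L$. Let $\zeta$ be a codimension two class, pulled back from a regular scheme, that is homologically trivial on the generic fibre.

Form the graph whose vertices are the components $Y_v$ of the special fibre and whose edges are its double surfaces $Y_\sigma$. An edge has weight $\rho_\sigma=L^2\cdot Y_\sigma$. It has length $l_\sigma=\mathrm{ord}(t)$ if the local equation along it is $xx'=t$. Give the vertex $v$ the mass $\mu_v=\zeta\cdot L\cdot Y_v$. The total mass is zero. Put
$$\mathcal E(\mathcal W,L,\zeta)=\min\Big\{\sum_\sigma l_\sigma j_\sigma^2/\rho_\sigma\ :\ j\text{ a real $1$-chain with }\partial j=\mu\Big\}.$$

**Lemma 4.3.**

(a) *Let $\mathcal W'\to\mathcal W$ be a refinement, or a base change of one, and let $H$ be ample on $\mathcal W'$. Then*
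$$\limsup_{\varepsilon\to0^+}\mathcal E(\mathcal W',L+\varepsilon H,\zeta)\le\mathcal E(\mathcal W,L,\zeta).$$

(b) *On a strictly semistable refinement of $\mathcal W$, we have $c(\zeta)\le\mathcal E(\mathcal W,L,\zeta)$.*

*Proof.* (a) The graph of $\mathcal W'$ contains a subdivision of the graph of $\mathcal W$, with the same total lengths. The surfaces along a subdivided edge map birationally onto the original surface. Components outside this subgraph map to curves or points, so they have mass zero.

As $\varepsilon\to0$, the weights on the subgraph tend to the old weights. The masses tend to the old masses, and to zero at the new vertices. The subgraph is connected and the total mass is zero, so a minimizing chain needs only an $O(\varepsilon)$ correction.

(b) By (a), we may assume that $\mathcal W$ is strictly semistable. Use the notation of (6). Flatness against $[gL]$ gives $\|dg\|^2=\sum g_v\mu_v=\sum j_\sigma(dg)_\sigma$. By Cauchy–Schwarz, $c(\zeta)\le\|dg\|^2\le\sum j_\sigma^2/\rho_\sigma$. ∎

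## 5. Uniform bounds at a bad prime

Let $V\to B$ be as in Lemma 4.2, with $V$ smooth. Let $z_1,\dots,z_r$ be codimension two cycles on $V$ that are flat at every closed point of $B$. By Lemma 3.1, they are cohomologically trivial on every geometric fibre.

Take $\pi:\mathcal X\to\mathcal S$ from Lemma 4.2, an ample class $L$ on $\mathcal X$, and classes $\zeta_i\in CH^2(\mathcal X)$ extending the pull-backs of the $z_i$. For $\lambda\in\mathbf Q^r$ put $\zeta_\lambda=\sum\lambda_i\zeta_i$.

Let $s\in\mathcal S(\bar F)$ be a point other than a puncture, defined over an extension $R'$ of ramification index $e$. Compute $c$ on a strictly semistable refinement of $\mathcal X_s$, and put
$$c_s(\lambda)=c(\zeta_\lambda)/e.$$
This quadratic form does not depend on $R'$.

**Proposition 5.1.**

(a) *The forms $c_s$ are bounded as $s$ ranges over the points with any given reduction.*

(b) *There is a constant $C$ such that $|c_s(\lambda)|\le C\|\lambda\|^2$ for all $s$ and all $\lambda$ for which $\zeta_\lambda$ vanishes in the Chow group of the generic fibre of $\mathcal X_s$.*

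For the proof, replace $R$ by the completion of its strict henselization. Let $\varpi$ be a uniformizer, and fix an embedding $\iota:\mathbf Q_\ell\to\mathbf C$.

Let $x$ be the reduction of $s$. It is a node, a point of a puncture, or neither; in the last case we call it ordinary. There are finitely many points of the first two kinds. For these we bound $c_s$ for all $s$ reducing to $x$. By polarization, it suffices to do this for one fixed class $\zeta$.

### 5.1. The upper bound

The graph of $\mathcal X_s$, with its weights and masses, depends only on $x$. At a node, all lengths are at most $e$. So Lemma 4.3 gives
$$c(\zeta)\le\mathcal E(\mathcal X_s,L,\zeta)\le C_0e, \tag{8}$$
with $C_0$ independent of $s$.

At a puncture, the edges associated with $\varpi$ have length $e$, while the others can be arbitrarily long. The inverse image of the puncture is a union of strictly semistable $R$-schemes $A_\alpha$, and each vertex belongs to exactly one of them. The vertices belonging to $A_\alpha$ are connected by edges of length $e$. Their total mass is the degree of $\zeta\cdot L$ on the generic fibre of $A_\alpha$, which is zero by flatness. So there is a fixed chain $j$ with $\partial j=\mu$ that uses only edges of length $e$. Thus (8) holds here too.

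By (6), a lower bound for $c_s$ follows from an upper bound for $A/e$.

### 5.2. The lower bound at a node

Near $x$, the curve $\mathcal S$ is étale over $\mathrm{Spec}\,R[t_1,t_2]/(t_1t_2-\varpi)$, with $x$ the only point above the origin. Fix the point $s_1$ reducing to $x$ with $t_1=t_2=\sqrt\varpi$. We compare every $s$ with $s_1$.

Write $t_i(s)=u_i\varpi'^{\,n_i}$, where $\varpi'$ is a uniformizer of $R'$ and the $u_i$ are units. Then $n_1+n_2=e$, and by symmetry we may assume $n_2\ge n_1$. Let $\mathcal S'$ be the pull-back of our neighbourhood of $x$ to $\mathrm{Spec}\,R'[y,y']/(yy'-\varpi')$ under
$$t_1=u_1y^{n_1}y'^{\,e},\qquad t_2=u_2y^{n_2}.$$
It is regular. The divisor $E=\{y=0\}$ is an affine line with coordinate $y'$, and it maps to $x$.

The point $s$ lifts to $(y,y')=(\varpi',1)$. The point $s_1$ lifts over an extension of some ramification index $e''$ over $R$, by solving $u_2y^{n_2}=\sqrt\varpi$. The value of $y'$ is integral because $2n_2\ge e$. Along this lift, $y$ has order
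$$\nu=e''/(2n_2)\ge e''/(2e).$$

Let $\mathcal X'\to\mathcal S'$ be a refinement of the pull-back of $\mathcal X$, of type $(\mathrm{div}\,y,\mathrm{div}\,y')$. It is regular, and $\mathcal X'_s$ is strictly semistable. Take $H$ relatively ample on $\mathcal X'$. By (8) and Lemma 4.3(a), we may choose $L'=L+\varepsilon H$ so that
$$\mathcal E(\mathcal X'_{s_1},L',\zeta)\le(C_0+1)e''. \tag{9}$$

**Lemma 5.2.** *Let $a$ be a system on $\mathcal X'_s$ that is primitive for $L'$. Then $[a]$ is the restriction of a class $\mathfrak a\in CH^2(\mathcal X')$, supported over $E$, such that $\mathfrak a\cdot L'$ has degree zero on every component of every fibre over $E$.*

*Proof.* Let $N_i$ be the components of the inverse image of $E$, and $N_\sigma$ the components of their intersections. Over $E\setminus\{0\}$, each open stratum is a torsor under a split torus over $Y^\circ\times(E\setminus\{0\})$, where $Y^\circ$ is an open stratum of $\pi^{-1}(x)$.

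This has two consequences. First, each $N_\sigma\to E$ has connected fibres. Second, the Picard group of the fibre of $N_i$ at $y'=1$ is generated by boundary divisors and by classes coming from $Y^\circ$. All these classes extend to $N_i$. So $a$ extends to a system on the $N_i$, which we still call $a$.

Let $M$ be the space of rational combinations of components of the fibre over $0\in E$. Each such component lies in exactly one $N_i$, so we may view $f\in M$ as a system on the $N_i$. Since $\sum N_i=\mathrm{div}\,y$, the computation giving (2) also gives
$$[b]\cdot[f]\cdot L'=-\sum_{\text{edges }\sigma}(\delta b)_\sigma\cdot(\delta f)_\sigma\cdot L'$$
for every system $b$ on the $N_i$.

Here $(\delta f)_\sigma$ is a divisor supported in one connected fibre of the threefold $N_\sigma\to E$. By Zariski's lemma, $(\delta f)_\sigma^2L'\le0$, with equality only if $(\delta f)_\sigma$ is a multiple of the whole fibre.

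Suppose that $f$ is in the kernel of the form $[f]\cdot[f']\cdot L'$ on $M$. Then every $(\delta f)_\sigma$ is a multiple of a fibre. By primitivity, $(\delta a)_\sigma\cdot L'$ has degree zero on the fibre at $1$, hence on all fibres. So $[a]\cdot[f]\cdot L'=0$.

By linear algebra, there is therefore $f_0\in M$ with $([a]+[f_0])\cdot[f]\cdot L'=0$ for all $f\in M$. Take $\mathfrak a=[a]+[f_0]$. The required vanishing holds over $0$ by construction. Over the other points of $E$ it follows from (1) and primitivity. ∎

Apply the lemma to the primitive system $a$ given by (6) for $\zeta$ on $\mathcal X'_s$. The push-forwards of $\mathfrak a^2$ and $\zeta\cdot\mathfrak a$ to $\mathcal S'$ are multiples of $E$. Restricting to $s$ shows that they are $AE$ and $-AE$. Along $s_1$ we therefore have $\mathfrak a^2=\nu A$ and $\zeta\cdot\mathfrak a=-\nu A$.

The classes $\zeta$ and $\zeta+\mathfrak a$ have the same masses on $\mathcal X'_{s_1}$. By (5), Lemma 4.3(b) and (9), computed along $s_1$,
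$$e''c_{s_1}+\nu A=c(\zeta+\mathfrak a)\le\mathcal E(\mathcal X'_{s_1},L',\zeta)\le(C_0+1)e''.$$
Hence $A/e\le2(C_0+1-c_{s_1})$, and this bound does not depend on $s$.

### 5.3. The lower bound at a puncture

The total space $\mathcal X$ is strictly semistable over $R$. Let $W_\beta$ be the components of its special fibre. Put
$$Y=\pi^{-1}(x),\qquad Z_\beta=W_\beta\cap Y,\qquad Z_{\beta\beta'}=W_\beta\cap W_{\beta'}\cap Y.$$
Each $Z_{\beta\beta'}$ is a union of smooth projective surfaces.

**Lemma 5.3.** *There are classes $\kappa_{\beta\beta'}=-\kappa_{\beta'\beta}\in H^2(Z_{\beta\beta'},\mathbf Q_\ell(1))$ such that*
$$\mathrm{cl}(\zeta)|_{Z_\beta}=\sum_{\beta'\ne\beta}\kappa_{\beta\beta'}\cdot W_{\beta'}\quad\text{in }H^4(Z_\beta,\mathbf Q_\ell(2)).$$
*The product is the cup product with the class of $W_{\beta'}$ taken with supports.*

*Proof.* Recall that $\mathcal S$ is a blow-up of $\mathcal S_0$. Let $x_0$ be the image of $x$, and let $E$ now denote the exceptional curve over $x_0$. Put $T=\pi^{-1}(E)$. Write $\Psi$ for the nearby cycles of $\mathbf Q_\ell(2)$ over $R$.

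We first show that $\zeta$ vanishes in $H^4(T,\Psi_{\mathcal X})$. Let $P\subset\mathcal X_0$ be the inverse image of the puncture. Its special fibre is the fibre $Y_0$ over $x_0$. Locally, the pair $(\mathcal X_0,P)$ is smooth over the product of a strictly semistable $R$-scheme with the constant pair $(\mathbf A^m,\{x_1\cdots x_m=0\})$. Hence $\Psi_{\mathcal X_0}|_{Y_0}=\Psi_P$, and
$$H^4(Y_0,\Psi_{\mathcal X_0})=H^4(P_{\bar F},\mathbf Q_\ell(2)).$$
Our cycle vanishes in this group by Lemma 3.1. Pulling back to $T$ proves the assertion.

Now use the monodromy filtration $M_\bullet$ of $\Psi=\Psi_{\mathcal X}$. Let $W^{(m)}$ be the disjoint union of the $(m+1)$-fold intersections of the $W_\beta$. By [Sa, §2],
$$\mathrm{gr}^M_r\Psi=\bigoplus_{p-q=r,\ p,q\ge0}\mathbf Q_{\ell,W^{(p+q)}}(2-p)[-p-q].$$
The map $\mathbf Q_\ell(2)\to\Psi$ factors through $M_0$ and induces restriction to $W^{(0)}$ in $\mathrm{gr}_0$. The component of the boundary map from $\mathrm{gr}_1$ to this summand is the alternating Gysin map from $W^{(1)}$.

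All these data descend to a finite residue field, so we may take parts of Frobenius weight zero. The class of $\zeta$ in $H^4(T,M_0)$ is the boundary of a weight zero class $\eta\in H^3(T,\Psi/M_0)$. The group
$$H^3(T,\Psi/M_2)=H^0(T\cap W^{(3)})(-1)$$
has weight $2$. So $\eta$ lifts to a weight zero class in $H^3(T,M_2/M_0)$.

Consider its image in $H^3(T,\mathrm{gr}_2)=H^1(T\cap W^{(2)})$. The only component of the special fibre of $\mathcal S$ through $x$ is $E$. So a component of $W^{(2)}$ that meets $Y$ is contained in $T$. Such a component is smooth and proper, and its $H^1$ has weight $1$. Therefore the image of $\eta$ restricts to zero in $H^3(Y,\mathrm{gr}_2)$.

It follows that $\eta|_Y$ lifts to $H^3(Y,\mathrm{gr}_1)$. Its component in $H^2(Y\cap W^{(1)},\mathbf Q_\ell(1))$ gives the required classes. ∎

The classes $\kappa$ need not be algebraic. What matters is that they live on finitely many fixed surfaces.

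Let $\mathcal X'$ be a strictly semistable refinement of $\mathcal X_s$, with components $Y'_i$ and natural map $\varphi:\mathcal X'\to\mathcal X$. Polarize it by $L'=L+\varepsilon H$ with $H$ ample. Write $\varphi^*W_\beta=\sum_i m_{\beta i}Y'_i$, so that $\sum_\beta m_{\beta i}=e$. For an edge $\sigma:i\to j$, put
$$\theta^{\beta\beta'}_\sigma=m_{\beta i}m_{\beta'j}-m_{\beta'i}m_{\beta j}.$$
This is the multiplicity of $Y'_j$ in $\varphi^*(m_{\beta i}W_{\beta'}-m_{\beta'i}W_\beta)$, a divisor in which $Y'_i$ does not occur. If it is nonzero, then $Y'_\sigma$ maps into $Z_{\beta\beta'}$.

Pull back the identity of Lemma 5.3 to $Y'_i$, multiply by $m_{\beta i}$, and sum over $\beta$. We get
$$e\,\mathrm{cl}(\zeta)|_{Y'_i}=\sum_{\beta<\beta'}\ \sum_{\sigma\text{ from }i}\theta^{\beta\beta'}_\sigma\,\gamma_\sigma(\varphi^*\kappa_{\beta\beta'}).$$
Pair this with the primitive system $a$ of (6). Since $\theta$ changes sign when $\sigma$ is reversed,
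$$eA=\sum_{\beta<\beta'}\ \sum_{\text{edges }\sigma}\theta^{\beta\beta'}_\sigma\ \varphi^*\kappa_{\beta\beta'}\cdot(\delta a)_\sigma. \tag{10}$$

Let $S$ be a component of $Z_{\beta\beta'}$. The functional $D\mapsto\iota(\kappa_{\beta\beta'}\cdot D)$ on $NS(S)$ is intersection with an element of $NS(S)_{\mathbf C}$. Write this element, once and for all, as a complex combination of nef classes $N$ such that $L-N$ is nef.

Suppose that $Y'_\sigma$ maps into $S$. On $Y'_\sigma$ we have $N^2\ge0$ and $0\le N\cdot L'\le L'^2=\rho_\sigma$. Since $(\delta a)_\sigma\cdot L'=0$, the Hodge index theorem gives
$$(N\cdot(\delta a)_\sigma)^2\le-\rho_\sigma\,(\delta a)_\sigma^2.$$
Also $|\theta^{\beta\beta'}_\sigma|\le e\,(|dm_\beta|_\sigma+|dm_{\beta'}|_\sigma)$, and $-\sum(\delta a)_\sigma^2=A$. Applying $\iota$ and Cauchy–Schwarz to (10), we obtain
$$A\le C_1\sqrt A\,\sum_\beta\|dm_\beta\|,$$
where $C_1$ depends only on $x$ and $\zeta$.

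Finally, $\|dm_\beta\|^2=-(\varphi^*W_\beta)^2L'^2$. As $\varepsilon\to0$, this tends to $-e\deg(W_\beta\cdot L^2\cdot Z_\beta)$. Choosing $\varepsilon$ small gives $A\le C_2e$, with $C_2$ independent of $s$.

### 5.4. Ordinary points

Let $x$ be ordinary, and let $s_0$ be an $R$-point reducing to $x$. Near $x$, refine $\mathcal X_{R'}$ to a family $\mathcal X'$ of type $(\mathrm{div}\,\varpi')$. Its fibres over $s$ and $s_0$ are strictly semistable. They have the same special fibre $Y'$, with the same restrictions of the $\zeta_\lambda$. By (1), the correction term depends only on these data. So $c_s=c_{s_0}$. This completes the proof of (a).

Now suppose that $\zeta_\lambda$ vanishes on the generic fibre of $\mathcal X_s$. By the localization sequence, $\zeta_\lambda+[a]=0$ in $CH^2(\mathcal X'_s)$ for some system $a$. By (1), the class $\zeta_\lambda+[a]$ on $\mathcal X'_{s_0}$ also restricts to zero in the Chow group of each component of $Y'$.

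Push forward to $\mathcal X_{s_0}$ and divide by the degree. By the projection formula, we get a system $a_0$ such that $\zeta_\lambda+[a_0]$ restricts to zero on each component $Y_i$ of $\pi^{-1}(x)$.

Let $u_\lambda=(\mathrm{cl}\,\zeta_\lambda|_{Y_i})_i$, and let
$$\Phi:\bigoplus H^2(Y_i,\mathbf Q_\ell(1))\to\bigoplus H^4(Y_i,\mathbf Q_\ell(2))$$
be the map given by formula (1). It is symmetric for Poincaré duality. We have shown that
$$u_\lambda\in\mathrm{Im}\,\Phi\qquad\text{and}\qquad c_s(\lambda)=-u_\lambda\cdot\Phi^{-1}u_\lambda .$$
By symmetry, the last expression does not depend on the choice of preimage.

Over a connected component of the ordinary locus, the strata form smooth proper families. There $\Phi$ is a morphism of lisse sheaves, and the $u_\lambda$ are global sections. So the subspace $\{\lambda\in\mathbf Q^r:u_\lambda\in\mathrm{Im}\,\Phi\}$ and the quadratic form $\iota(u_\lambda\cdot\Phi^{-1}u_\lambda)$ on it do not depend on $x$. The ordinary locus has finitely many components, and (b) follows. ∎

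**Remark.** Suppose that numerical and homological equivalence agree for one-cycles on threefolds over $\bar{\mathbf F}_p$. Then the last argument applies to every $\lambda$, and Theorem B holds on all of $U(\bar K)$.

## 6. The specialization theorems

Let $X$ be a threefold over $K(B)$, and let $\pi:V\to B$ be a smooth projective model. Let $z_1,\dots,z_r\in CH^2(X)_{\rm hom}$. By Theorem A, we may represent them by cycles on $V$ that are flat at every point of $B$.

Choose cycles $z'_j$, rationally equivalent to $z_j$ on $V$, that meet all the $z_i$ properly. The divisor $D_{ij}=\pi_*(z_i\cdot z'_j)$ represents $\langle z_i,z_j\rangle$. Write $z_\lambda=\sum\lambda_iz_i$, and define $z'_\lambda$ similarly.

**Proposition 6.1.** *The estimate*
$$\langle z_{\lambda,s},z_{\lambda,s}\rangle=\sum\lambda_i\lambda_j\,h_{D_{ij}}(s)+O(\|\lambda\|^2) \tag{11}$$
*holds uniformly in each of the following two ranges:*

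(i) *all $\lambda$, and all $s$ whose residue degrees above a certain finite set of places are at most a given bound;*

(ii) *all pairs $(s,\lambda)$ with $s\in U(\bar K)$ and $z_{\lambda,s}=0$.*

*Proof.* We may discard finitely many $s$, and so assume that $z_{i,s}$ and $z'_{j,s}$ are disjoint. At each place we compare the local index of $z_{\lambda,s}$ and $z'_{\lambda,s}$ with the corresponding combination of local Weil functions for the $D_{ij}$.

*Almost all finite places.* Spread out $V\to B$, the cycles and the divisors $D_{ij}$ over $\mathcal O_K[1/N]$. Also spread out resolutions of the components of the singular fibres to smooth projective families. By Lemma 3.1 and smooth proper base change, after enlarging $N$ each $z_i$ has degree zero on every surface in every fibre.

So $z_i$ pulls back to a flat class on any regular alteration of the model over $s$. The correction term in (7) is zero. The local index is therefore exactly the Weil function defined by the model.

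*The remaining finite places.* Use the family of §5. Extend the pull-backs of $z_i$ and $z'_i$ to classes with supports $\zeta_i$ and $\zeta'_i$. After adding vertical cycles, we may assume that they are equal in $CH^2(\mathcal X)$.

The push-forward of $\zeta_i\cdot\zeta'_j$ is a divisor on $\mathcal S$. Its horizontal part is the pull-back of $D_{ij}$, multiplied by the degree of the alteration on the fibres. After normalization, the first term of (7) is therefore a Weil function for $D_{ij}$, up to a bounded function.

The second term of (7) is $O(\|\lambda\|^2)$ by Proposition 5.1. In range (i) we use part (a), since only finitely many reductions occur. In range (ii) we use part (b).

*Archimedean places.* Fix $z=z_i$, $z'=z'_j$ and a Kähler metric on $V(\mathbf C)$. Choose Green forms $g,g'$ of logarithmic type, with smooth curvature forms $\omega,\omega'$. By [GS2, §2.1], the current $G=\pi_*(g\wedge\delta_{z'}+\omega\wedge g')$ satisfies
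$$dd^cG+\delta_{D_{ij}}=\pi_*(\omega\wedge\omega').$$
The right side has an $L^p$ density for some $p>1$, as one sees by making $\pi$ locally monomial. Its local potentials are thus continuous. So $G/2$ is a Weil function for $D_{ij}$. Outside a finite set, it is computed by integrating over the fibres.

Choose a smooth form $a_s$ on $X_s$ with $dd^ca_s=-\omega|_{X_s}$. Twice the local index is
$$\int_{z'_s}(g+a_s)=G(s)+\int_{X_s}a_s\wedge\omega'.$$
By Lemma 3.1, $\omega$ and $\omega'$ are exact over a small disc around any point of $B(\mathbf C)$, including points with singular fibre. Write $\omega=d\alpha$ and $\omega'=d\alpha'$ there.

Let $\mathcal G$ be the Green operator of $X_s$. We may take $a_s$ to be a constant multiple of $\partial^*\bar\partial^*\mathcal G^2\omega$. The Kähler identities then give
$$\|da_s\|\le C\|d^*\mathcal Gd\alpha\|\le C\|\alpha\|$$
in $L^2(X_s)$, with $C$ an absolute constant. By Stokes' theorem, $|\int a_s\wedge\omega'|\le C\|\alpha\|\,\|\alpha'\|$. This is bounded over a smaller disc, because the fibres have constant volume. Compactness of $B(\mathbf C)$ gives a uniform bound.

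Summing over all places proves (11). ∎

**Proof of Theorem B.** Use range (i) and polarize. ∎

For Theorem C we need the sign of the geometric pairing $Q(z)=\deg\langle z,z\rangle$. Write $j:U\to B$ for the inclusion, and put $R^m=R^m\pi_*\mathbf Q|_U$.

Since $U$ is affine, the class of a homologically trivial cycle lies in $H^1(U,R^3)\subset H^4(X_U)$. Lemma 3.1 and the Leray spectral sequence show that $\mathrm{cl}(z)$ lies in the subspace $H^1(B,j_*R^3)$, and that $Q(z)$ is its cup square.

Let $L$ be relatively ample, and write $R^3=P\oplus LR^1$ for the Lefschetz decomposition. Zucker [Zu] proved that, for a polarized variation of Hodge structure $\mathbb V$ on $U$, cup product polarizes a Hodge structure on $H^1(B,j_*\mathbb V)$. This structure is compatible with the Leray spectral sequence. Hence:

$(*)$ On rational Hodge classes, the cup square is positive definite on $H^1(B,j_*P)$ and negative definite on $L\,H^1(B,j_*R^1)$.

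Fix a height $h\ge0$ on $B$ attached to a $\mathbf Q$-divisor of degree one. For any divisor $D$, Néron's estimate gives
$$h_D=(\deg D)\,h+O(1+\sqrt h). \tag{12}$$

**Proof of Theorem C.** A cycle that is not homologically trivial stays nonzero in every fibre over $U$. So we may assume $\Gamma\subset CH^2(X)_{\rm hom}$.

We may also assume $\dim X=3$. In dimension $2$, pull back to $X\times\mathbf P^1$. In dimension greater than $3$, restrict to a smooth complete intersection threefold and shrink $U$. By weak Lefschetz and semisimplicity of monodromy, $R^3$ is a direct summand of the corresponding local system for the threefold. So $\mathrm{cl}$ remains injective on $\Gamma$.

The map $L^2:\mathrm{Pic}^0\to\mathrm{Alb}$ is an isogeny of abelian schemes over $U$. For $z\in\Gamma$, let $D_z\in\mathrm{Pic}^0(X)_{\mathbf Q}$ be the unique class with $\mathrm{alb}(L^2D_z)=\mathrm{alb}(Lz)$. Put
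$$z^-=L\cdot D_z,\qquad z^+=z-z^-.$$
This decomposition is linear in $z$ and commutes with specialization. Hence $z_s=0$ implies $z_s^+=z_s^-=0$.

The zero-cycle $Lz^+$ has torsion Albanese image, so its class in $H^1(U,R^5)$ is zero. Thus $\mathrm{cl}(z^+)$ and $\mathrm{cl}(z^-)$ lie in the two summands of $(*)$. Since $\mathrm{cl}$ is injective on $\Gamma$, the rational quadratic form $Q(z^+)-Q(z^-)$ is positive definite. So it is at least $c_0\|z\|^2$ for some $c_0>0$.

Now suppose that $z\ne0$ and $z_s=0$. Apply (11) in range (ii) to $z^+$ and to $z^-$, subtract, and use (12). We obtain
$$0\ \ge\ c_0\|z\|^2h(s)-C\|z\|^2\big(1+\sqrt{h(s)}\big),$$
with $C$ independent of $z$ and $s$. Therefore $h(s)$ is bounded. ∎

**Proof of Corollary D.** Here $z=z^+$, so $Q(z)>0$ by $(*)$. By Theorem B and (12), the points in question have bounded height. Northcott's theorem shows that there are finitely many. ∎
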